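\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\Qbar{\bar{\Q}}
\def\HH{\mathfrak{H}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\tr{\operatorname{tr}}
\def\im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\cl{\mathrm{cl}}
\def\eps{\varepsilon}
\def\pair#1#2{\langle #1,#2\rangle}
\def\sumQ{\sideset{}{'}\sum}

\title{On the number of elliptic curves in an isogeny class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an isogeny class of elliptic curves over a number field of degree $d$ has at most $C_\eps d^{1+\eps}$ members. The constant depends neither on the field nor on the curves, and the exponent $1$ cannot be lowered.

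Over $\Q$ the bound $8$ was obtained by Kenku from the list of possible isogeny degrees. We use no such list. We study instead the N\'eron--Tate pairings between the Galois conjugates of a point on a modular curve and their Hecke translates.

One step of the proof shows that if the Galois group of a field of degree $d$ acts by scalars on the $N$-torsion of a curve without complex multiplication, then $N\le C_\eps d^{1+\eps}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$, let $G_K=\Gal(\Qbar/K)$, and let $E$ be an elliptic curve over $K$. Each $K$-rational isogeny of $E$ restricts the image of $G_K$ in the automorphism group of the Tate module. We wish to know how many such restrictions can hold at once.

When $K=\Q$, Mazur \cite{mazur} determined the possible prime degrees of isogenies, and Kenku \cite{kenku} deduced that an isogeny class has at most $8$ members. The smallness of isogeny classes underlies finer results on Galois images. For example, Greenberg, Rubin, Silverberg and Stoll \cite{GRSS} use the fact that a curve over $\Q$ has at most one rational $p$-isogeny when $p\ge7$. They show that a rational $7$-isogeny is the only constraint on the $7$-adic image of a curve without complex multiplication (CM).

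\begin{defn}
Let $V(E/K)$ be the set of $\Qbar$-isomorphism classes of elliptic curves that are isogenous to $E$ over $\Qbar$ and have $j$-invariant in $K$. If $E_1,E_2$ are non-CM curves over $\Qbar$, let $[E_1:E_2]$ be the least degree of an isogeny between them, or $\infty$ if there is none.
\end{defn}

If $E$ is non-CM, then $V(E/K)$ is in bijection with the $K$-isogeny class of $E$, and with the set of $K$-rational cyclic subgroups of $E$. Our main result is the following.

\begin{thm}\label{main}
For every $\eps>0$ there is a constant $C_\eps$ such that, for every number field $K$ of degree $d$ and every elliptic curve $E$ over $K$, both $V(E/K)$ and the $K$-isogeny class of $E$ have at most $C_\eps d^{1+\eps}$ elements.
\end{thm}

The exponent is best possible. If $K$ is the Hilbert class field of an imaginary quadratic field and $E$ has CM by the maximal order, then the class of $E$ has at least $d/2$ members. The constant $C_\eps$ is effective, and no form of the Riemann hypothesis is used.

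\begin{cor}
A non-CM elliptic curve over a number field $K$ of degree $d$ has a $K$-rational $p$-isogeny for at most $(1+\eps)\log_2d+\log_2C_\eps$ primes $p$.
\end{cor}

Theorem \ref{main} bounds the number of isogenies and not their degrees. In particular it does not answer Serre's uniformity question, or its analogue for isogenies in every degree.

We know of no bound in the literature for the size of an isogeny class in terms of $d>1$ alone, of the kind that Merel \cite{merel} gave for torsion. For a fixed prime $p$, the number of cyclic $p$-power isogenies of a non-CM curve is bounded ineffectively in terms of $p$ and $d$ (see \cite{CT}). Prime degrees over a fixed field were studied by Momose \cite{momose} and by Larson and Vaintrob \cite{LV}. Banwait and Derickx \cite{BD} bounded them in terms of $d$ under a condition on the signature. The possible shapes of isogeny graphs are studied in \cite{BGN}. The general bounds depend on the height of the curve, and come from the isogeny estimates of Masser and W\"ustholz \cite{MW}.

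We will need those estimates in the following form, together with one case of the Birch and Swinnerton-Dyer conjecture. Let $h_F$ denote the stable Faltings height.

\begin{thm}[\cite{GR}, Th\'eor\`eme 1.4]\label{isog}
If $E_1,E_2$ are elliptic curves over $K$ that are isogenous over $\Qbar$, then there is an isogeny between them of degree at most $10^{13}d^2\max(h_F(E_1),\log d,1)^2$.
\end{thm}

\begin{thm}[\cite{KL}; see also \cite{kato}, Corollary 14.3]\label{koly}
Let $f$ be a newform of weight $2$ and trivial character, with abelian variety $A_f$. If $L(f,1)\ne0$, then $A_f(\Q)$ is finite.
\end{thm}

Here is an outline of the proof. A non-CM isogeny class is a product of finite trees, which can be large by being long or by being thick. The next two theorems treat these two possibilities.

\begin{thm}\label{long}
There is an absolute constant $C$ with the following property. If $E_1,E_2$ are non-CM curves with $j$-invariants in $K$, and $Cd^{40}\le[E_1:E_2]<\infty$, then
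$$
\sum_{\sigma:K\to\Qbar}\frac1{[E_1^\sigma:E_2]}\ \ge\ \frac12 .
$$
\end{thm}

\begin{thm}\label{thick}
If $E$ is a non-CM curve over $K$ and $G_K$ acts on $E[N]$ by scalars, then $N\ll_\eps d^{1+\eps}$.
\end{thm}

The difficulty in Theorem \ref{thick} lies with integers $N$ that have many prime factors. Ramification gives a lower bound for $d$ at each prime separately, but these bounds cannot be multiplied together.

Both theorems concern the Galois orbit $D$ of a point $x$ on a modular curve. Theorem \ref{koly} gives an explicit combination of Hecke operators that kills, or nearly kills, the class of $D$. We pair this relation with $x$. One term is the N\'eron--Tate height of $x$, which is large by Theorem \ref{isog}, and we must show that the other terms cannot cancel it.

In \S\ref{greensect} and \S\ref{heightsect} we write those terms as nonnegative intersection numbers, with an error of size $\log(\text{level})/\text{index}$ at the bad places. In \S\ref{thetasect} we construct effective combinations of Hecke correspondences that act as zero on the Jacobian. These give upper bounds for the intersection numbers. We prove Theorem \ref{long} in \S\ref{longsect} and Theorem \ref{thick} in \S\ref{thicksect}. In \S\ref{finalsect} we deduce Theorem \ref{main} by averaging over the isogeny class.

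Several ideas come from earlier work. Formula \eqref{pairI} is a sharp form, for modular curves, of the inequality of Mumford \cite{mumford}. Green functions of modular curves have been bounded by many authors; see \cite{bruin}. Parent \cite{parent} used rank zero quotients to bound the heights of quadratic points on $X_0(p)$, and Bilu and Parent \cite{BP} played height bounds against isogeny estimates. Generating series of height pairings appear in \cite{GZ}, and the Galois action on isogeny trees is from \cite{elkies}. Our use of test functions with nonnegative Fourier transform resembles \cite{CE}, and the last step of \S\ref{thicksect} resembles the resonance method \cite{sound}.

Implied constants depend at most on $\eps$, and in \S\ref{thicksect} on a parameter $\theta$. We write $\tau(n)$, $\sigma_1(n)$ and $\omega(n)$ for the number of divisors, the sum of the divisors, and the number of prime factors of $n$.

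\section{Green functions on modular curves}\label{greensect}

Fix a positive integer $L$ divisible by $12$. Let $X=X_\Gamma$ be the modular curve over $\Qbar$ attached to a group $\Gamma$ with $\pm\Gamma(L)\subseteq\Gamma\subseteq\SL_2(\Z)$, and let $\kappa$ be the degree of $j$ on $X$. For $X(L)$ we have $\kappa\asymp L^3$.

Sums $\sum_v$ run over the places of a sufficiently large number field, weighted as in the absolute Weil height. Put $\rho_v(n)=-\log|n|_v$ if $v$ is finite and $\rho_v(n)=\log3n$ if $v$ is infinite. Then $\sum_v\rho_v(n)\le2\log3n$. We abbreviate $\rho=\rho_v(L)$.

At a place $v$ we view $X$ as a Riemann surface or as a Berkovich curve; see \cite{thuillier} for potential theory on the latter. Let $\mu_1$ be the uniform measure on $|j|=1$ if $v$ is infinite, and the point mass at the Gauss point if $v$ is finite. Put $\mu=\kappa^{-1}j^*\mu_1$. Let $g_v(x,y)$ be the symmetric Green function whose Laplacian in $y$ is $\mu-\delta_x$ and whose $\mu$-mean is zero. On the $j$-line it is
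$$
g^1(a,b)=\log^+|a|+\log^+|b|-\log|a-b|.
$$
If $\pi$ is a covering of modular curves, then
\begin{equation}\label{push}
g_v(\pi x,y)=\sum_{y'\in\pi^*y}g_v(x,y').
\end{equation}

\begin{lem}\label{lower}
We have $g_v(x,y)\ge-O(\rho/\kappa)$ for all $x,y$.
\end{lem}

\begin{proof}
By \eqref{push} we may take $X=X(L)$. Since $g_v$ is superharmonic in each variable outside the support of $\mu$, we may assume that $x$ and $y$ lie in that support.

Suppose $v$ is finite. The region $|j|>1$ is a disjoint union of open discs, one about each cusp $c$, and $\mu$ is supported on their boundary points $\zeta_c$. The function $g_v(\cdot,\zeta_{c'})$ is harmonic, hence constant, on each disc. So it is enough to bound $g_v(c,\zeta_{c'})$. If $u$ is a product of real powers of modular units with divisor $c-\kappa^{-1}j^*\infty$, then
$$
g_v(c,\cdot)=\kappa^{-1}\log^+|j|-\log|u|+\text{constant}.
$$
As the $\mu$-mean is zero, it suffices to find such a $u$ with $\log|u(\zeta_{c'})|\ll\rho L^{-3}$ for all $c'$.

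Index the cusps by primitive vectors $\pm w\in(\Z/L\Z)^2$, and let $f(w)$ be the required order at $w$. Then $\sum f(w)=0$ and $\sum|f(w)|\le4$. For $a\ne0$, the Siegel unit $g_a$ has order $\frac L2B_2(\{a\wedge w/L\})$ at $w$. Its leading coefficient there has absolute value $|1-e^{2\pi ik/L}|_v$ if $a=kw$, and $1$ otherwise \cite[Chapter 2]{KuL}. Put
$$
F(w)=\frac{2\pi^2}L\sum_{k\ge1,\ (k,L)=1}\frac{\text{M\"ob}(k)f(kw)}{k^2}
$$
for primitive $w$, and $F(w)=0$ for other $w$. Write $F(w)=\sum_am_ae^{2\pi i\,a\wedge w/L}$. The $m_a$ are real, $m_0=0$, and $m_a\ll L^{-3}$. By the Fourier expansion of $B_2$, the product $u=\prod g_a^{m_a}$ has order $\frac L{2\pi^2}\sum_{k\ge1}F(kw)/k^2=f(w)$ at $w$. Now $|u(\zeta_{c'})|$ is the absolute value of the leading coefficient at $c'$, and $\prod_{0<k<L}(1-e^{2\pi ik/L})=L$. This gives the required bound.

Suppose $v$ is infinite. Let $G=-\log\tanh(\dist/2)$ be the Green function of the upper half-plane $\HH$, and let $A$ average over hyperbolic discs of radius $1$. Then $G-AG$ is nonnegative, and vanishes at distance greater than $1$. Summing it over $\Gamma(L)$ gives a function $k_x\ge0$ on $Y(L)$ with mean value $c/\kappa$, where $c$ is absolute. By Selberg's bound $\lambda_1\ge3/16$ \cite{selberg}, $A$ has norm at most an absolute constant $c'<1$ on $L^2$ functions of mean zero. Hence
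$$
G_x=\sum_{i\ge0}A^i(k_x-c/\kappa)
$$
converges. Its Laplacian is the normalized hyperbolic measure minus $\delta_x$. Every term is at least $-c/\kappa$. Since $x$ and $y$ lie above a fixed compact subset of $Y(1)$, the Cauchy--Schwarz inequality shows that the $i$-th term at $y$ is $O(c'^i)$ for $i\ge1$. Thus $G_x(y)\ge-O(\rho/\kappa)$.

Square integrable harmonic functions on $Y(L)$ are constant. So $g_v(x,\cdot)-G_x$ is a constant plus $\kappa^{-1}$ times a fixed continuous function on $Y(1)$. By \eqref{push}, the hyperbolic mean of $g_v(x,\cdot)$ is $\kappa^{-1}$ times that of $g^1(j(x),\cdot)$. Therefore the constant is $O(1/\kappa)$, and the lemma follows.
\end{proof}

We next attach an open disc $B_x\subset X(L)$ to each $x\in Y(L)$. Let $y_v(x)$ be the imaginary part of the corresponding point of the standard fundamental domain if $v$ is infinite, and put $y_v(x)=1$ if $v$ is finite. Call $x$ \emph{cuspidal at $v$} if $v$ is finite and $|j(x)|_v>1$, or if $v$ is infinite and $y_v(x)\ge3$.
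\begin{itemize}
\item If $x$ is cuspidal, $B_x$ is the disc $|q|<1$, respectively $\im z>2$, about the nearest cusp. Its coordinate is $t=q^{1/L}$, respectively $t=e^{2\pi i(z-2i)/L}$.
\item If $x$ is not cuspidal and $v$ is infinite, $B_x$ is the hyperbolic disc of radius $1$ about $x$.
\item If $x$ is not cuspidal and $v$ is finite, choose $L_0\in\{3,4\}$ prime to $v$. Let $t$ be a coordinate on the residue disc of $x$ in $Y(L_0)$, with $t(x)=0$. Then $B_x$ is the sheet through $x$ above $|t|<|L|^2$.
\end{itemize}
To justify the last case, note that multiplication by $n$ in a formal group maps $|z|<|n|$ bijectively onto $|z|<|n|^2$. Extend $P\in E_x[L]$ to a section $P_t$ of the universal curve over the residue disc. For $|t|<|L|^2$, subtracting the small $L$-th division point of $LP_t$ turns $P_t$ into a torsion section. Thus the covering splits over this disc. We also obtain two facts for later use.
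\begin{enumerate}
\item[(T1)] On $B_x$, the $L$-torsion points move by at most $|t|/|L|$.
\item[(T2)] Distinct $n$-torsion points are at distance at least $|n|$.
\end{enumerate}
Let $b_v(x,\cdot)\ge0$ be the Green function of $B_x$ with pole $x$, extended by zero.

\begin{lem}\label{disc}
On $X(L)$ we have $g_v(x,y)\ge b_v(x,y)-O(\rho/\kappa)$. The sum of $g_v(x,y)-b_v(x,y)$ over any set of points $y\ne x$ in one noncuspidal fibre of $j$ is $O(\rho)$.
\end{lem}

\begin{proof}
The function $g_v-b_v$ is harmonic on $B_x$, except that in the infinite noncuspidal case we must first subtract $\kappa^{-1}\log^+|j|=O(1/\kappa)$. So the first assertion follows from Lemma \ref{lower} and the minimum principle.

It is now enough to bound from above the sum over a whole fibre $j^*a$. By \eqref{push} the sum of the $g_v$ is $g^1(j(x),a)$. If $v$ is finite and $x$ is cuspidal, this equals the sum of the $b_v$. If $v$ is infinite, the sum of the $b_v$ does not depend on $L$, and has the same singularities as $g^1$. The difference is bounded, by compactness if $x$ is not cuspidal and by the $q$-expansion of $j$ if it is.

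In the remaining case $X(L_0)$ has good reduction, so its Green function is $-\log|t|$ on the residue disc of $x$ and zero elsewhere. Each fibre of $X(L)\to X(L_0)$ therefore contributes at most $2\rho$, and at most $24$ of them lie above $a$.
\end{proof}

\section{The height pairing}\label{heightsect}

Let $J$ be the Jacobian of $X$. By the Manin--Drinfeld theorem, every divisor on $X$ has a well defined class in $J(\Qbar)\otimes\R$ if we send the cusps to zero. Let $\pair{\cdot}{\cdot}$ be the N\'eron--Tate pairing, and let $h(x)$ be the Weil height of $j(x)$, with $h=0$ at the cusps.

The adelic line bundle $\kappa^{-1}j^*\mathcal O(1)$ has curvature $\mu$ and self-intersection zero. So the arithmetic Hodge index theorem (see \cite{zhang}) gives
\begin{equation}\label{hodge}
\pair xy=\frac{h(x)+h(y)}\kappa-\sum_vg_v(x,y)\qquad(x\ne y).
\end{equation}
The formula remains true for $x=y$ if $g_v(x,x)$ is read as $\lim_{y\to x}(g_v(x,y)+\log|f(y)|_v)$, where $f$ is a rational function with a simple zero at $x$.

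Let $\pi:X(L)\to X$ be the projection, and let $\tilde x$ be a lift of a point $x$ that is not a cusp. By Lemma \ref{disc} we can fix an absolute constant $c_0$ such that
\begin{equation}\label{Iv}
I_v(x,y):=g_v(x,y)+c_0\rho/\kappa\ \ge\sum_{\tilde y\in\pi^*y}b_v(\tilde x,\tilde y)\ \ge\ 0.
\end{equation}
Put $I=\sum_vI_v\ge0$. Then
\begin{equation}\label{pairI}
\pair xy=-I(x,y)+O\Bigl(\frac{h(x)+h(y)+\log L}\kappa\Bigr)\qquad(x\ne y).
\end{equation}
Recall that $12h_F=h+O(\log(2+h))$ (see \cite{silverman}), and that an isogeny of degree $\nu$ changes $h_F$ by at most $\frac12\log\nu$. In particular $h(y)\ll h(x)+\log2\nu$ if $E_x$ and $E_y$ are joined by such an isogeny.

\begin{lem}\label{diag}
If $x\in Y(L)$ and $h=h(x)$, then $\pair xx=h/6+O(h/L+\log(2+h)+\log L)$.
\end{lem}

\begin{proof}
By Lemma \ref{disc} we may replace $g_v$ by $b_v$ in \eqref{hodge}, at a cost of $O(\log L)$. The Kodaira--Spencer map identifies the cotangent line at $x$ with the square of the Hodge line. With the resulting norms, $\sum_v\log\|df\|_v=-2h_F(E_x)+O(1)$.

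If $x$ is not cuspidal at $v$, the limit of $b_v+\log|f|$ at $x$ is $\log\|df\|_v+O(\rho)$. If $x$ is cuspidal, then $dt/t=L^{-1}dq/q$, and $dq/q$ has norm $1$ for finite $v$ and norm $\asymp y_v(x)$ for infinite $v$. So the limit is
$$
\log\|df\|_v-\log|t(x)|-\log y_v(x)+O(\rho).
$$
The terms $-\log|t(x)|$ add up to $O(h/L+1)$. By concavity the terms $\log y_v(x)$ add up to $O(\log(2+h))$.
\end{proof}

For general $X$ we have $\pair xy=\sum_{\tilde y\in\pi^*y}\pair{\tilde x}{\tilde y}$. So Lemma \ref{diag} and \eqref{pairI} imply, for non-CM $x$, that
\begin{equation}\label{upper}
\pair xx\ll h(x)+\log L.
\end{equation}

For the rest of this section, $x,y$ are non-CM points of $X$, possibly equal, and $\lambda:E_y\to E_x$ is an isogeny of degree $\nu$. Let $\delta_v$ be the maximum, over lifts $\tilde y\ne\tilde x$ of $y$, of
$$
\begin{cases}
b_v(\tilde x,\tilde y)&\text{if $v$ is finite and $\tilde x$ is not cuspidal,}\\
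0&\text{if $v$ is finite and $\tilde x$ is cuspidal,}\\
\log^+(1/\dist(\tilde x,\tilde y))&\text{if $v$ is infinite.}
\end{cases}
$$
Fix a large absolute constant $c_1$, and put
$$
\delta_v^*=\max\bigl(0,\ \delta_v-c_1\rho_v(L\nu)-\log^+y_v(\tilde x)\bigr).
$$
We say that $v$ is \emph{close} if $\delta_v^*>0$.

\begin{prop}\label{isogpair}
Let $h=h(x)$, and let $s$ be the number of cusps of $X$. Then
$$
\pair xy=\mathbf 1_{x=y}\,\frac h6+O\Bigl(\sum_v\delta_v^*+\frac{hs}\kappa+\log\bigl(L\nu(2+h)\bigr)\Bigr).
$$
\end{prop}

\begin{proof}
Note that $s/\kappa\ge1/L$. By \eqref{hodge} and Lemmas \ref{disc} and \ref{diag}, it is enough to bound $\sum_vS_v$, where $S_v=\sum_{\tilde y\ne\tilde x}b_v(\tilde x,\tilde y)$. If $\tilde x$ is not cuspidal, only $O(1)$ lifts lie in $B_{\tilde x}$, so $S_v\ll\delta_v+\rho$.

Suppose $\tilde x$ is cuspidal. Let $c$ be the nearby cusp of $X$, let $w$ be its width, and let $u=t^{L/w}$ be the coordinate at $c$. We claim that
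\begin{equation}\label{cuspS}
S_v\le-\log|u(x)|+\delta_v+O(\rho_v(L\nu)).
\end{equation}
If $x=y$, this follows by taking the product over the nontrivial $(L/w)$-th roots of unity. If $x\ne y$, then $S_v$ is the Green function of the disc $|u|<1$, and we need a lower bound for $|1-u(y)/u(x)|$. For infinite $v$ it is $\gg e^{-\delta_v}/L$. For finite $v$, the Tate parameters satisfy $q_x^a=q_y^b$ with $ab\mid\nu$. If $a\ne b$, then $|u(x)|\ne|u(y)|$. If $a=b$, then $u(y)/u(x)$ is a nontrivial root of unity of order dividing $L\nu$. This proves \eqref{cuspS}.

Finally, $-\log|u(x)|\le I_v(x,c)$ by \eqref{Iv}. Since $\pair xc=0$, formula \eqref{pairI} gives $I(x,c)\ll(h+\log L)/\kappa$. Summing over the cusps completes the proof.
\end{proof}

Suppose $v$ is close, and $\delta_v$ is attained at $\tilde y$. If $v$ is finite, let $\mathfrak a$ be the ideal $\{|z|\le e^{-\delta_v}\}$. By (T1) there is an isomorphism $\iota:E_x\to E_y$ modulo $\mathfrak a$ that matches the level structures of $\tilde x$ and $\tilde y$. Put $\alpha=\lambda\iota\in\End(E_x\bmod\mathfrak a)$. If $v$ is infinite, represent $\tilde x,\tilde y$ by points $z,z'\in\HH$ at distance $e^{-\delta_v}$, and let $\alpha\in M_2(\Z)$ be the matrix of determinant $\nu$ given by $\lambda$, so that $\alpha z'=z$.

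\begin{lem}\label{endo}
If $v$ is close, then $\Z[\alpha]$ is an imaginary quadratic order, in which $\alpha$ has norm $\nu$.
\end{lem}

\begin{proof}
Let $v$ be finite. We must show that $\alpha\notin\Z$. If $\alpha=r\in\Z$, then $r^2=\nu$ and $\lambda$ kills $E_y[r]$ modulo $\mathfrak a$. By (T2) it kills $E_y[r]$. So $\lambda/r$ is an isomorphism congruent to $\iota^{-1}$. By (T2) again it matches the level structures, contradicting $\tilde y\ne\tilde x$.

Let $v$ be infinite. Since $z\ne z'$, the matrix $\alpha=\bigl(\begin{smallmatrix}a_1&a_2\\a_3&a_4\end{smallmatrix}\bigr)$ is not scalar. Put $q_\alpha(z)=a_3z^2+(a_4-a_1)z-a_2$. Then
\begin{equation}\label{displ}
|q_\alpha(z)|/\im z=2\sqrt{\det\alpha}\,\sinh\bigl(\tfrac12\dist(z,\alpha z)\bigr),
\end{equation}
and $\dist(z,\alpha z)=e^{-\delta_v}$. The left side is at least $1$ if the discriminant of $q_\alpha$ is positive, and at least $1/y_v(\tilde x)$ if it is zero. Both are impossible when $v$ is close.
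\end{proof}

\section{A relation among Hecke correspondences}\label{thetasect}

Let $\phi$ be a real function on $M_2(\Q)$ that is supported on a lattice, periodic under a smaller lattice, and invariant under $\Gamma$ on both sides. Let $\hat\phi$ be its finite-adelic Fourier transform for the pairing $\tr(\lambda\bar\lambda')$. Here the bar denotes the adjugate, and $M_2(\hat\Z)$ has volume $1$. For $R>0$ put
$$
\Theta_\phi(R)=\sum_{\lambda\in\Gamma\backslash\GL_2(\Q)^+}\phi(\lambda)\,e^{-2\pi\det\lambda/R}\,\lambda\ \in\ \End(J)\otimes\R .
$$
In such sums we represent a point $y$ by some $z\in\HH$ and write $\lambda y=\Gamma\lambda z$.

\begin{prop}\label{theta}
$\Theta_\phi(R)+R^2\Theta_{\hat\phi}(1/R)=0$.
\end{prop}

\begin{proof}
This is a form of the functional equation of Godement and Jacquet \cite{GJ}. The sign is essential, so we include the argument. For $z,z'\in\HH$ and $\lambda=\bigl(\begin{smallmatrix}a_1&a_2\\a_3&a_4\end{smallmatrix}\bigr)$, let
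$$
p_+=\frac{(a_3\bar z'+a_4)z-(a_1\bar z'+a_2)}{\sqrt{\im z\im z'}},
$$
and define $p_-$ with $z'$ in place of $\bar z'$. Then $|p_+|^2-|p_-|^2=4\det\lambda$, and $p_+^2$ is harmonic of degree $2$. By Poisson summation,
$$
\vartheta_\phi(u)=\sum_{\lambda\in M_2(\Q)}\phi(\lambda)\,p_+^2\,e^{-\pi u(|p_+|^2+|p_-|^2)/2}
$$
satisfies $\vartheta_\phi(u)=-u^{-4}\vartheta_{\hat\phi}(1/u)$.

Let $f$ be a cusp form of weight $2$. Multiply by $f(z)\im z$, integrate over $\Gamma\backslash\HH$, and unfold. The function $f(z)p_+^2\im z$ is holomorphic in $z$. If $\det\lambda<0$, the exponential is radial about $\lambda\bar z'$, where this function vanishes, so the contribution is zero. The terms with $\det\lambda=0$ contribute zero because $f$ is cuspidal. If $\det\lambda>0$, the exponential is radial about $\lambda z'$, and the mean value property gives $-4u^{-1}\im z'\,e^{-2\pi u\det\lambda}(f|\lambda)(z')$. Taking $u=1/R$ proves the relation on cusp forms, on which $\End(J)\otimes\R$ acts faithfully.
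\end{proof}

Suppose now that $\phi\ge0$ and $\hat\phi\ge0$, and put
$$
W(\lambda)=\phi(\lambda)e^{-2\pi\det\lambda/R}+R^2\hat\phi(\lambda)e^{-2\pi R\det\lambda}.
$$
Define the \emph{mass} of $W$ to be $\|W\|=\sum_\lambda W(\lambda)\log(2[E_y:E_{\lambda y}])$, where $y$ is any non-CM point.

\begin{cor}\label{pos}
If $x,y$ are non-CM points with $h(x)=h(y)=h\ge\log L$, then
$$
\sum_{\lambda y\ne x}W(\lambda)I(x,\lambda y)\ \ll\ h\Bigl(\frac{\|W\|}\kappa+\sum_{\lambda y=x}W(\lambda)\Bigr).
$$
\end{cor}

\begin{proof}
By Proposition \ref{theta}, $\sum W(\lambda)\pair x{\lambda y}=0$. Apply \eqref{pairI} and \eqref{upper}.
\end{proof}

Every term on the left is nonnegative, and all multiples of $\lambda$ give the same point $\lambda y$. So an intersection number is small whenever many multiples of $\lambda$ have large weight.

\section{Isogenies of large degree}\label{longsect}

In this section $X=X_0(N)$, where $N$ is large, and $L=12N$, $R=N^{1/3}$. We have $\kappa\ge N$ and $s\ll N^{1/2+\eps}$. Let $\mathcal E$ be the order of integer matrices that are upper triangular modulo $N$, and let $w=\bigl(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\bigr)$.

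Let $Z_k$ be the sum of the $\lambda\in\Gamma\backslash\mathcal E$ of determinant $k$. Thus $Z_k(E,C)$ is the sum of the $(E',C')$ over isogenies $E\to E'$ of degree $k$ that carry $C$ into $C'$. At most $\sigma_1(k/a)$ kernels meet $C$ in a group of order $a$, and each allows at most $\sigma_1(a)$ choices of $C'$. Hence $\deg Z_k\ll k^{1+\eps}$.

The Fourier transform of $\phi=\mathbf 1_{\mathcal E}$ is $N^{-1}\mathbf 1_{w^{-1}\mathcal E}$, so $\|W\|\ll N^{1+\eps}$. Let $\nu(y)$ be the least $k$ such that $x\in Z_ky$, or $\infty$ if there is none. For non-CM points, the $\lambda$ with $\lambda y=x$ lie on one line modulo $\Gamma$. The two parts of $W$ contribute $O(\sqrt{R/\nu(y)})$ and $O(R^2N^{-1}\sqrt{N/R})=O(1)$ to the sum over that line. Corollary \ref{pos} becomes
\begin{equation}\label{pos0}
\sum_ke^{-2\pi k/R}\sum_{x'\in Z_ky,\ x'\ne x}I(x,x')\ \ll\ h\bigl(N^\eps+\sqrt{R/\nu(y)}\bigr).
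\end{equation}

\begin{lem}\label{kill}
The following operator annihilates $J_0(N)(\Q)\otimes\R$:
$$
\Lambda=\sum_k\frac{e^{-2\pi k/R}}kZ_k-\sum_k\frac{e^{-2\pi kR/N}}k\,wZ_k .
$$
\end{lem}

\begin{proof}
By Proposition \ref{theta}, splitting the integral at $u=1/R$, we have $\Lambda=2\pi\int_0^\infty\Theta_\phi(1/u)\,du$. This is the value at $1$ of the analytic continuation of the Dirichlet series with coefficients $Z_k$. On the isotypic part of a newform $f$, that series is the product of $L(f,\cdot)$ and an entire operator-valued function, by the local theory of \cite{GJ} at the primes dividing $N$. So $\Lambda$ vanishes on this part if $L(f,1)=0$. By Theorem \ref{koly}, no other newform occurs in $J_0(N)(\Q)\otimes\R$.
\end{proof}

\begin{lem}\label{near0}
Let $x$ be non-CM with $h=h(x)\ge N^{1/4}$. If $x\in Z_\nu y$ with $\nu\le N^{1/20}$, then
$\pair xy=\mathbf 1_{x=y}\,h/6+O(hN^{-1/8})$.
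\end{lem}

\begin{proof}
By Proposition \ref{isogpair}, we need only bound $\sum\delta_v^*$. Let $v$ be close, and let $\alpha$ be as in Lemma \ref{endo}. There are $\gg R/\sqrt\nu$ elements $\beta=a+b\alpha$ with $b\ge1$ and norm $k\le R$. If $v$ is finite we may also require that $k$ be prime to $v$. We attach to $\beta$ a point $x'\in Z_kx$.

Let $v$ be finite, and write $x=(E,C)$. The kernel of $\beta$ is \'etale, so it lifts to a subgroup $G\subset E$. Then $E/G\cong E$ modulo $\mathfrak a$, so $E/G$ underlies a point $\tilde x'\in B_{\tilde x}$ with $b_v(\tilde x,\tilde x')\ge\delta_v-2\rho$. Let $x'=(E/G,C')$ be its image on $X$. Since $\beta$ preserves $C$ modulo $\mathfrak a$, (T1) and (T2) show that $E\to E/G$ carries $C$ into $C'$.

Let $v$ be infinite. Then $\beta\in\mathcal E$, and we take $x'=\beta z$. Since $q_\beta=bq_\alpha$ and $\det\beta\ge3b^2/4$, formula \eqref{displ} gives $\dist(z,\beta z)\ll\sqrt\nu\,e^{-\delta_v}$.

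In both cases $I_v(x,x')\ge\delta_v^*$ if $x'\ne x$. Each term of $Z_kx$ arises from $O(1)$ elements $\beta$, and only $O(\sqrt R)$ terms with $k\le R$ have $x'=x$. So \eqref{pos0} for the pair $(x,x)$ gives $(R/\sqrt\nu)\sum\delta_v^*\ll h\sqrt R$. Hence $\sum\delta_v^*\ll hN^{1/40-1/6}\le hN^{-1/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{long}]
Let $N=[E_1:E_2]$. The cyclic isogeny $E_1\to E_2$ defines a point $x\in X_0(N)(K)$. Let $D$ be the sum of its Galois conjugates. By Theorem \ref{isog}, $h=h(x)\ge N^{1/4}$ if $C$ is large. For $y\in D$ put
$$
S(y)=\sum_k\frac{e^{-2\pi k/R}}k\sum_{x'\in Z_ky,\ x'\ne x}I(x,x').
$$
We claim that $S(y)\ll hN^{-1/40}$.

Suppose $x'$ first occurs in $Z_ky$. Then it occurs once in each $Z_{kt^2}y$ and nowhere else. Its coefficient in $S(y)$ is therefore $O((kR)^{-1/2})$ times its coefficient in \eqref{pos0}. So the points with $k\nu(y)>N^{1/20}$ contribute $O(hN^\eps R^{-1/2}+hN^{-1/40})$. For each remaining point we have $x\in Z_{k\nu(y)}x'$, so $I(x,x')\ll hN^{-1/8}$ by Lemma \ref{near0} and \eqref{pairI}. The coefficients of these points add up to $O(N^{1/20+\eps})$. This proves the claim.

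Now expand the equation $\pair x{\Lambda D}=0$ of Lemma \ref{kill} by means of \eqref{pairI}. The error terms add up to $O(dhN^{-1/3+\eps})$. In the first sum of $\Lambda$, the terms with $x'=x$ are nonnegative, and we keep the one with $k=1$, $y=x$. In the second sum the numbers $I(x,x')$ enter with a positive sign, and we discard them. If $x\in wZ_ky$, then $k=[E_y:E_2]\,t^2$ for some integer $t$. We conclude that
$$
0\ \ge\ \pair xx\Bigl(e^{-2\pi/R}-\zeta(2)\sum_{y\in D}\frac1{[E_y:E_2]}\Bigr)-O(dhN^{-1/40}).
$$
By Lemma \ref{near0}, $\pair xx\ge h/7$. Since $\zeta(2)<2$ and $dN^{-1/40}\le C^{-1/40}$, the theorem follows for large $C$.
\end{proof}

\section{The case where Galois acts by scalars}\label{thicksect}

In this section we prove Theorem \ref{thick}. Let $\mathcal X$ be the modular curve over $\Q$ that classifies elliptic curves with a basis of the $N$-torsion given up to scalars. Each geometric component of $\mathcal X$ is a copy of $X_\Gamma$, where $\Gamma$ consists of the matrices that are scalar modulo $N$. Here $\kappa\gg N^{3-\eps}$ and $s=\kappa/N$. We take $L=12N$. For points on different components we put $\pair xy=I(x,y)=0$.

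If $E$ is non-CM, all points of $\mathcal X$ above $j(E)$ have the same degree over $\Q$, which we call $d(E,N)$. Fix $\theta$ with $1/2<\theta<1$, and put $\eta=(1-\theta)/10$. We must bound $d(E_0,N_0)/N_0^\theta$ from below, uniformly in $E_0$ and $N_0$.

Choose $E$ isogenous to $E_0$, and $N$ dividing $N_0$, so that $d(E,N)/N^\theta$ is minimal. It is enough to reach a contradiction when
$$
d:=d(E,N)\le N^\theta
$$
and $N$ is sufficiently large in terms of $\theta$. The symbol $o(\cdot)$ refers to $N\to\infty$.

The curves isogenous to $E$ are the vertices of a restricted product of trees, one for each prime $\ell$. The group $\mathcal G$ of those $\sigma\in G_\Q$ for which $E^\sigma$ is isogenous to $E$ acts on each tree by isometries \cite{elkies}. In each tree the orbit of $E$ has a centre, which is a vertex or the midpoint of an edge. Let $\cl(\sigma)$ be the squarefree part of $[E^\sigma:E]$. Then $\ell\mid\cl(\sigma)$ exactly when $\sigma$ reverses a central edge at $\ell$. The values of $\cl$ form a subgroup $\mathcal N$ of $\Q^\times/(\Q^\times)^2$ of order at most $d$.

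For $N'\mid N$, let $E_{N'}$ be obtained from $E$ by moving, at each $\ell\nmid N'$, to the central vertex or to the nearer end of the central edge. The cyclic isogeny $E\to E_{N'}$ has degree prime to $N'$ and is defined over $\Q(j(E))$. So $d(E_N,N)\le d$, and we may assume that $E=E_N$.

Fix a point $x\in\mathcal X$ above $j(E)$. Let $D$ be the sum of its $d$ conjugates, and let $h=h(x)$. Two suitable quotients of $E$, with $j$-invariants in $\Q(x)$, are joined by a cyclic isogeny of degree $N^2$. Theorem \ref{isog} gives $N\ll d(h+\log N)$, so
\begin{equation}\label{hbig}
h\ge N^{9\eta}.
\end{equation}

For $y\in D$, call an isogeny $E_y\to E_x$ \emph{scalar} if its matrix on $N$-torsion is a scalar, which need not be invertible. Let $r(y)^2$ be the least degree of a scalar isogeny, with $r(y)=\infty$ if there is none. For $k$ prime to $N$, let $P_k$ be the correspondence on $\mathcal X$ given by cyclic isogenies of degree $k$, and let $f_k$ be the multiplicity of $x$ in $P_kD$.

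\begin{lem}\label{count}
\begin{enumerate}
\item For $U\ge1$, there are $O(U^\theta N^\eps)$ points $y\in D$ with $r(y)\le U$. Hence $\sum_{r(y)\ge U}1/r(y)\ll U^{\theta-1}N^\eps$.
\item We have $f_k\le1$, and $f_k=0$ unless $k$ is a squarefree member of $\mathcal N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y=x^\sigma$ with $\sigma\in\mathcal G$, and put $n=\cl(\sigma)$. Let $\lambda$ be a scalar isogeny of least degree, let $t$ be the largest divisor of $N$ that divides $\lambda$, and put $N'=N/t$. Then $r(y)\ge t\sqrt n$, and $\lambda/t$ acts as an invertible scalar on $N'$-torsion.

Let $x'$ be $E_{N'}$ with the level $N'$ structure induced from $x$. At primes dividing $N'$, the curves $E_{N'}^\sigma$ and $E_{N'}$ have the same vertex. At other primes the vertex of $E_{N'}^\sigma$ is determined by $n$. The level structure of $x'^\sigma$ is transported from $x'$ by an isogeny of degree prime to $N'$. Thus $x'^\sigma$ depends only on $(t,n)$. By minimality, the number of $y$ with a given $(t,n)$ is at most
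$$
d/d(E_{N'},N')\le t^\theta .
$$

There is a set of at most $\log_2d$ primes whose valuations distinguish the elements of $\mathcal N$. Hence
$$
\sum_{n\in\mathcal N}n^{-1/4}\le\prod_{i\le\log_2d}(1+i^{-1/4})\ll N^\eps .
$$
The number in (1) is at most $\sum_{t\sqrt n\le U}t^\theta\le U^\theta\tau(N)\sum_nn^{-\theta/2}$, which proves (1).

If $x\in P_ky$, then $t=1$. Also $k$ is squarefree because $E=E_N$, so $n=k$. This proves (2).
\end{proof}

\begin{lem}\label{near1}
If $y\in D$ and $r(y)\le N/2$, then $\pair xy=\mathbf 1_{x=y}\,h/6+O(hN^{-8\eta})$.
\end{lem}

\begin{proof}
We may assume that $x$ and $y$ lie on the same component. Apply Proposition \ref{isogpair} to a scalar isogeny of degree $\nu\le N^2/4$. By \eqref{hbig}, it suffices to show that no place is close.

Suppose $v$ is close. We claim that $\alpha-a$ is divisible by $N$ for some $a\in\Z$. For infinite $v$ this is the definition of a scalar isogeny. For finite $v$, some $\alpha-a$ kills all $N$-torsion sections modulo $\mathfrak a$. The affine algebra $A$ of $E[N]$ has different $(N)$, so an element of $A$ whose values lie in $\mathfrak a$ belongs to $N^{-1}\mathfrak aA$. Hence $\alpha-a$ kills the group scheme $E[N]$ on the special fibre, and the claim holds there.

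It follows that the discriminant of $\Z[\alpha]$ is at most $-3N^2$. Then $\nu\ge3N^2/4$, a contradiction.
\end{proof}

Put $H=\pair xx$, so $H\sim h/6$. For $k$ prime to $N$ let
$$
I_k=\sum_{x'\in P_kD,\ x'\ne x}I(x,x').
$$
By \eqref{pairI},
\begin{equation}\label{Pk}
\pair x{P_kD}=f_kH-I_k+O(k^{1+\eps}dhN^{-3+\eps}).
\end{equation}

Identify the components of $x$ and of $y\in D$ with $X_\Gamma$. The scalar isogenies from $y$ to points of the component of $x$ are then given by a lattice $\mathcal L=\Z\Delta+NM_2(\Z)$, where $\Delta$ is diagonal and invertible modulo $N$. If the components agree, $\Delta=1$. We will use the bound
\begin{equation}\label{Lcount}
\#\,\Gamma\backslash\{\lambda\in\mathcal L:\det\lambda=k,\ \gcd(\lambda,N)=t\}\ \ll\ N^\eps\,t\,k^{1+\eps}.
\end{equation}
Indeed $\lambda/t$ has $\sigma_1(k/t^2)$ possible classes modulo $\SL_2(\Z)$. It also has $O(N^\eps)$ possible residues modulo $N/t$, so each class gives $O(t^3N^\eps)$ cosets of $\Gamma$.

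\begin{prop}\label{I1}
$I_1=o(h)$.
\end{prop}

\begin{proof}
Let $y\in D-\{x\}$ lie on the component of $x$, so $\mathcal L=\Z+NM_2(\Z)$. On $\mathcal L$, the trace modulo $N^2$ is invariant under multiplication by $\Gamma(N)$. Put
$$
F(a)=\sum_{a'\equiv a\ (N^2)}e^{-\pi a'^2/N^2},\qquad
\phi_0(\lambda)=\mathbf 1_{\mathcal L}(\lambda)F(\tr\lambda).
$$
By Poisson summation $F(a)=N^{-1}\sum_{b\bmod N^2}F(b)e^{2\pi iab/N^2}$. It follows that $\hat\phi_0$ is supported on $N^{-2}M_2(\Z)$, and
$$
N^4\hat\phi_0(\lambda/N^2)=\sum_bF(b),
$$
where $b$ runs over the residues modulo $N^2$ with $\lambda\equiv b\pmod N$ and $\tr\lambda\equiv2b\pmod{N^2}$. So both $\phi_0(\lambda)$ and $N^4\hat\phi_0(\lambda/N^2)$ are nonnegative, are supported on $\mathcal L$, and are
$$
\ll\sum_{a\equiv\tr\lambda\ (N^2)}e^{-\pi a^2/4N^2}.
$$

Apply Corollary \ref{pos} with $R=N^2$ and $\phi(\lambda)=\sum_{\gamma\in\Gamma(N)\backslash\Gamma}\phi_0(\gamma\lambda)$. This sum has $O(N^\eps)$ terms. If $\lambda\in\mathcal L$ has trace congruent to $a$ modulo $N^2$, then $4\det\lambda\equiv a^2\pmod{N^2}$ and $\gcd(\lambda,N)\mid a$. Therefore \eqref{Lcount} gives
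$$
\|W\|\ll N^{2+\eps}\sum_{a\in\Z}\gcd(a,N)\,e^{-\pi a^2/4N^2}\ll N^{3+2\eps}.
$$
The matrices $\lambda=1,\dots,N$ give the point $y$ a total weight $\gg N$. The $\lambda$ with $\lambda y=x$ have total weight $O(N^{1+\eps}/r(y))$. Hence
$$
I(x,y)\ll hN^\eps\bigl(1/N+1/r(y)\bigr).
$$
By Lemma \ref{count}, the points with $r(y)\ge N^\eta$ contribute $O(hN^\eps(d/N+N^{\eta(\theta-1)}))$ to $I_1$. By Lemmas \ref{count} and \ref{near1} and by \eqref{pairI}, the others contribute $O(hN^{-7\eta+\eps})$.
\end{proof}

\begin{prop}\label{tail}
Let $R_0=N^{2+\eta}$. Then $\sum_{k>N^{2/3}}e^{-k/R_0}I_k/k=o(h)$.
\end{prop}

\begin{proof}
Let $y\in D$ and $\phi=\mathbf 1_{\mathcal L}$. Then $\hat\phi(\lambda/N)$ equals $N^{-3}$ if $\lambda\in M_2(\Z)$ and $\tr(\Delta\bar\lambda)\equiv0\pmod N$, and is zero otherwise.

Consider an $\SL_2(\Z)$-class of integer matrices with $\gcd(\lambda,N)=t$. By the Smith normal form, the trace condition determines one diagonal entry of an element of $\SL_2(\Z/N\Z)$ modulo $N/t$ in terms of the other. Given both, there are $O(N^{1+\eps})$ choices for the remaining entries. So the class contains $O(tN^{2+\eps})$ cosets that satisfy the condition, and there are $O(N^{2+\eps}k^{1+\eps})$ such cosets of determinant $k$. With \eqref{Lcount} this shows, for $R\ge1$, that
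$$
\|W\|\ll(R^2+N^3)(NR)^\eps .
$$
The two parts of $W$ give the $\lambda$ with $\lambda y=x$ total weights $O(\sqrt R/r(y))$ and $O(R^2N^{-3}\cdot N/\sqrt R)$.

Let $M\ge N^{2/3}$, and take $R=\max(M,N^{4/3})$. If $M<k\le2M$, each point of $P_ky$ on the component of $x$ has total weight $\gg\sqrt{R/M}$. We sum Corollary \ref{pos} over $y\in D$ and use Lemma \ref{count}(1) with $U=1$. The result is
\begin{align*}
\sum_{M<k\le2M}\frac{I_k}k
&\ll\frac{hM^\eps}{\sqrt{MR}}\Bigl(d\Bigl(1+\frac{R^2}{N^3}+\frac{R^{3/2}}{N^2}\Bigr)+\sqrt R\Bigr)\\
&\ll hM^\eps\Bigl(\frac dN\Bigl(1+\frac M{N^2}\Bigr)+N^{-1/3}\Bigr).
\end{align*}
Summing over dyadic $M$ with the factor $e^{-M/R_0}$ gives $O(hN^\eps(N^{-9\eta}+N^{-1/3}))$.
\end{proof}

Let $\xi=\log N\,(\log\log N)^{1/2}$ and $Q=N\prod_{\ell\le\xi}\ell$. Then $\omega(Q)=o(\log N)$. We write $\sum'$ for a sum over positive integers prime to $Q$. The members of $\mathcal N$ prime to $Q$ are distinguished by at most $\log_2N$ primes, each larger than $\xi$. So Lemma \ref{count}(2) gives
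\begin{equation}\label{flips}
\sumQ_{k>1}\frac{\tau(k)f_k}k\le(1+2/\xi)^{\log_2N}-1=o(1).
\end{equation}
It remains to study
$$
S=\sumQ_{1<k\le N^{2/3}}\frac{I_k}k .
$$
The next two propositions contradict each other, and so they complete the proof of Theorem \ref{thick}.

\begin{prop}
$S=(1+o(1))H$.
\end{prop}

\begin{proof}
Let $\mathcal J$ be the Jacobian of $\mathcal X$. For $k$ prime to $N$, the Hecke operators $T_k=\sum_{t^2\mid k}P_{k/t^2}$ commute and are self-adjoint. So $\mathcal J(\Q)\otimes\R$ has an orthogonal basis of eigenvectors. By Eichler--Shimura theory and Theorem \ref{koly}, each has the eigenvalues of a newform $f$ of weight $2$, trivial character and level dividing $N^2$, with $L(f,1)=0$.

On such a vector, $\Lambda=\sum'_ke^{-k/R_0}T_k/k$ has eigenvalue
$$
\frac1{2\pi i}\int_{\mathrm{Re}\,u=2}L^Q(f,1+u)\,\Gamma(u)R_0^u\,du,
$$
where $L^Q$ omits the Euler factors at primes dividing $Q$. The integrand has no pole at $u=0$, so we may move the contour to $\mathrm{Re}\,u=-1/2$. There the convexity bound gives $L^Q(f,1+u)\ll4^{\omega(Q)}(N(1+|u|))^{1+\eps}$. The eigenvalue is thus $O(N^{1+\eps}R_0^{-1/2})=o(1)$.

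By Galois invariance and \eqref{Pk},
$$
|\pair x{\Lambda D}|=d^{-1}|\pair D{\Lambda D}|\le o(1)\pair xD=o(H).
$$
On the other hand, the coefficient of $P_k$ in $\Lambda$ is $(1+O(1/\xi))e^{-k/R_0}/k$. We expand $\pair x{\Lambda D}$ by \eqref{Pk}. The error terms add up to $O(R_0dhN^{-3+\eps})=o(H)$. By \eqref{flips} and Propositions \ref{I1} and \ref{tail}, what is left is $H-(1+o(1))S+o(H)$.
\end{proof}

\begin{prop}
$S\le\bigl(1-\tfrac1{12}\log2+o(1)\bigr)H$.
\end{prop}

\begin{proof}
For a prime $\ell=N^u$, put $\beta(\ell)=2/(3(1-u))$ if $1/3<u\le2/3$, and $\beta(\ell)=1$ otherwise. Let $\beta(k)$ be the maximum of $\beta(\ell)$ over the primes dividing $k$, with $\beta(1)=1$. Then $1\le\beta\le2$. Define
$$
A=\sumQ_{k\le N}\frac{\beta(k)}kP_k,\qquad A^2=\sumQ_kc_kP_k .
$$
Positivity of the height pairing gives $\pair x{A^2D}=d^{-1}\pair{AD}{AD}\ge0$.

Counting paths in the trees shows that $P_k$ occurs in $P_{k_1}P_{k_2}$ only if $k=ab$, $k_1=an$ and $k_2=bn$. Its multiplicity is then $n\prod_{\ell\mid n}(1+O(1/\ell))$, which is $(1+o(1))n$ when $n\le N$ is prime to $Q$. Hence
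$$
kc_k=(1+o(1))\sum_{ab=k}\ \sumQ_{n\le N/\max(a,b)}\frac{\beta(an)\beta(bn)}n .
$$
Let $\Omega=\log N\prod_{\ell\mid Q}(1-1/\ell)$, which tends to infinity. By M\"obius inversion, $\sum'_{n\le N^u}1/n=(u+o(1))\Omega$ uniformly for $1/3\le u\le1$. In particular $c_k\ll\tau(k)\Omega/k$.

We have $\beta(n)^2\le1+\sum_{\ell\mid n}(\beta(\ell)^2-1)$. So Mertens' theorem gives
$$
\frac{c_1}\Omega\le1+\int_{1/3}^{2/3}\Bigl(\frac4{9(1-u)^2}-1\Bigr)(1-u)\frac{du}u+o(1)
=\frac43-\frac{\log2}9+o(1).
$$
Now let $k=N^u$ be prime to $Q$, with $0<u\le2/3$. Up to $o(1)$, the ratio $kc_k/\Omega$ is at least
$$
\begin{cases}
2\beta(k)(1-u)&\text{if $k$ is prime,}\\
2(1-u)+(1-u/2)&\text{if $k$ is the square of a prime,}\\
4(1-u)&\text{otherwise.}
\end{cases}
$$
Each of these is at least $4/3$.

Expand $\pair x{A^2D}$ by \eqref{Pk}. The error terms add up to $O(N^{2+\eps}dhN^{-3})=o(H)$. By \eqref{flips}, the terms $c_kf_kH$ with $k>1$ add up to $o(\Omega H)$. Since every $I_k$ is nonnegative, we get
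$$
0\le\Bigl(\frac43-\frac{\log2}9+o(1)\Bigr)\Omega H-\Bigl(\frac43+o(1)\Bigr)\Omega S ,
$$
as required.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{finalsect}

Write $V=V(E/K)$. Suppose $E'$ and $E''$ are $K$-isogenous to $E$ and have the same $j$-invariant. Let $F=\End(E_{\Qbar})\otimes\Q$. The space $\Hom(E',E'')\otimes\Q$ has dimension one over $F$ and contains a nonzero $K$-rational element, so $E'$ and $E''$ are isomorphic over $KF$. Since $[KF:K]\le2$, at most $6$ members of the $K$-isogeny class share a $j$-invariant. It is therefore enough to bound $|V|$.

\subsection*{Curves with complex multiplication}
The $j$-invariants belonging to one order of $F$ are conjugate over $\Q$, so each conductor contributes at most $d$ members to $V$. Let $f_0$ be the least common multiple of the conductors that occur. For each prime power $p^a$ exactly dividing $f_0$, the field $KF$ contains the ring class field of conductor $p^a$. These fields are linearly disjoint over the Hilbert class field, and have degree at least $p^{a-1}(p-1)/3$ over it. Hence $f_0\ll d^2$, and $|V|\le d\,\tau(f_0)\ll d^{1+\eps}$.

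\subsection*{The shape of the class}
From now on $E$ is non-CM. Then $V=\prod_pV_p$, where $V_p$ is the subtree fixed by $G_K$ in the tree at $p$. It is finite by Theorem \ref{isog}. Choose a longest path $S_p$ in $V_p$. Let $k_p$ be its length, and let $r_p$ be the largest distance from a vertex of $V_p$ to $S_p$. Put
$$
n=\prod_pp^{k_p},\qquad m=\prod_pp^{r_p}.
$$
Call the vertex of $S_p$ nearest to a given vertex its \emph{foot}. An end of $S_p$ is the foot of no other vertex of $V_p$. An interior vertex is the foot of at most $(p-1)p^{i-1}$ vertices at distance $i\ge1$. Hence
\begin{equation}\label{shape}
|V|\le\tau(n)\,m .
\end{equation}

Consider the foot of a vertex at distance $r_p$ from $S_p$. By the maximality of $S_p$, three paths of length $r_p$ leave it in different directions within $V_p$. They correspond to three $G_K$-stable cyclic subgroups of order $p^{r_p}$ with pairwise trivial intersections. So $G_K$ acts by scalars on the $p^{r_p}$-torsion at this vertex. Doing this for all $p$, we find a curve $E_0\in V$ such that $G_K$ acts by scalars on $E_0[m]$. In particular $m\le|V|$. Also $2^{\omega(n)}\le|V|$.

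Let $C$ be the constant of Theorem \ref{long}. If $n\le(Cd^{40})^4$, then $\tau(n)\ll d^\eps$. Theorem \ref{thick} gives $m\ll d^{1+\eps}$, and we are done by \eqref{shape}.

\subsection*{Averaging over the class}
Suppose that $n>(Cd^{40})^4$. The distances from any vertex to the two ends of $S_p$ add up to at least $k_p$. So one of the ends is at mean distance at least $k_p/2$ from the vertices of $V_p$. Let $E_1\in V$ be given by these ends.

As $E_2$ runs over $V$, the number $\log[E_1:E_2]$ is at most $\log n$ and has mean at least $\frac12\log n$. Thus $[E_1:E_2]\ge n^{1/4}$ for at least a third of the $E_2$. Applying Theorem \ref{long} to each of them gives
\begin{equation}\label{avg}
\frac{|V|}6\le\sum_{\sigma:K\to\Qbar}\ \sum_{E_2\in V}\frac1{[E_1^\sigma:E_2]} .
\end{equation}

The inner sum is zero unless $E_1^\sigma$ is isogenous to $E$. In that case it equals
$$
\prod_p\Sigma_p,\qquad\Sigma_p=\sum_{a\in V_p}p^{-\dist(u_p,a)},
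$$
where $u_p$ is the vertex of $E_1^\sigma$. If $p\nmid n$, then $\Sigma_p\le1$. If $p\nmid m$, then $V_p$ is a path, so $\Sigma_p\le(p+1)/(p-1)$. The product of these factors over $p\mid n$ is $O(\omega(n)^2)$.

Suppose $p\mid m$. The vertices whose foot is at distance $i\ge1$ from the foot of $u_p$ contribute at most $2(r_p+1)p^{-i}$. The vertices with the same foot as $u_p$ lie at no more than $2r_p+1$ different distances from $u_p$, and each distance contributes at most $3/2$. So $\Sigma_p\le5(r_p+1)$, and the product of these factors is $O(m^\eps)$.

The inner sum in \eqref{avg} is therefore $O(\omega(n)^2m^\eps)$, which is $O(|V|^{2\eps})$. Hence $|V|^{1-2\eps}\ll d$. Since $\eps$ is arbitrary, Theorem \ref{main} follows. \qed

\end{document}
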